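# Global weak solutions for compressible viscous flow and strong-slip thin films without the Bresch–Desjardins relation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence of weak solutions, for arbitrary finite-energy data, to the compressible Navier–Stokes equations on $\mathbb T^2$ and $\mathbb T^3$ with a general viscous stress. Subject to growth conditions, the viscosities may depend on the density with no relation between them, may be arbitrarily anisotropic, and may be nonlinear in the strain rate. We also prove existence for the two-dimensional strong-slip thin-film model, a problem left open by Kitavtsev, Laurençot and Niethammer. The main step shows that a measure-valued solution satisfying a local energy inequality has no density oscillations.

## 1. Introduction

On the torus $\mathbb T^d$, $d\in\{2,3\}$, consider
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla P(\rho)=\operatorname{div}S(\rho,Du)-\nu u.\tag{1.1}$$
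Here $Du$ is the symmetric gradient, and the friction coefficient $\nu\ge0$ may vanish. An isotropic Newtonian fluid has $S=2\mu(\rho)Du+\lambda(\rho)\operatorname{div}u\,I$.

Kitavtsev, Laurençot and Niethammer [KLN] constructed weak solutions of the one-dimensional strong-slip lubrication model. They pointed out that their method does not reach the two-dimensional model
$$\begin{gathered}\partial_th+\operatorname{div}(hu)=0,\\ \partial_t(hu)+\operatorname{div}(hu\otimes u)=\operatorname{div}\big(2\mu_0h(Du+\operatorname{div}u\,I)\big)+h\nabla\big(\sigma\Delta h-\Pi(h)\big)-\nu u .\end{gathered}\tag{1.2}$$
The stress in (1.2), which is also the physical shallow-water stress, violates the Bresch–Desjardins (BD) relation $\lambda=2(\rho\mu'-\mu)$.

### Previous results

Large-data existence for $d\ge2$ has required special structure in the stress.

* **Constant shear viscosity.** Lions [L] and Feireisl, Novotný and Petzeltová [FNP] treat constant $\mu,\lambda$ through the effective viscous flux. Vaigant and Kazhikhov [VK] allow $\lambda=\rho^\beta$ when $d=2$.
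* **The BD relation.** This gives a bound on a density gradient [BD], which leads to weak solutions [VY, LX, BVY], also with capillarity [AS].
* **Anisotropy.** Bresch and Jabin [BJ] allow small, density-independent anisotropy. Bresch and Burtea [BB] treat the Stokes and stationary systems.
* **Nonlinear stresses.** Weak solutions are known for exponential growth [M] and for laws that force $\operatorname{div}u\in L^\infty$ [FLM]. For polynomial growth, [BLS] lists existence as open.

For the stress in (1.2), large radial solutions without capillarity were recently obtained in [Li]. To our knowledge, no existence theorem for general large data allowed a density-dependent shear viscosity outside the BD class.

### New results

Fix $T>0$ and let $Q=(0,T)\times\mathbb T^d$. We write $L^mL^n=L^m(0,T;L^n(\mathbb T^d))$, $m'=m/(m-1)$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$.

Fix $\gamma>1$, $k\ge0$, $p\ge2$, $a\in[0,1)$ and $b\in[0,\frac13]$, with $b=0$ if $k=0$. Put
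$$W(\rho)=\rho^\gamma+\rho^{-k}.$$
The admissible densities are $\rho>0$ if $k>0$, and $\rho\ge0$ if $k=0$. We assume that $P(\rho)$ and the symmetric matrix $S(\rho,\xi)$ are continuous for admissible $\rho$ and symmetric $\xi$, and that the following hold.

**(P)** $P\in C^2(0,\infty)$, $P'>0$, and $P\asymp\rho^\gamma$ as $\rho\to\infty$. If $k>0$, then $-P\asymp\rho^{-k}$ as $\rho\to0$.

**(S1)** $S$ is $C^1$ for $\rho>0$. For $\rho$ in each compact subset of $(0,\infty)$,
$$\partial_\xi S\,\zeta:\zeta\ge c\langle\xi\rangle^{p-2}|\zeta|^2,\qquad|\partial_\xi S|\le C\langle\xi\rangle^{p-2},\qquad|\partial_\rho S|\le C\langle\xi\rangle^{p-1}.$$

**(S2)** For some $C_0$, the function $\Xi=C_0W+S:\xi$ satisfies
$$\Xi\ge W,\qquad|\xi|^p\le CW^b\,\Xi,\qquad|S|\le CW^{a/p}\,\Xi^{1/p'}.$$

**(E)** With $\ell_0=\frac bp+(\frac1p-\frac1d)_+$, there is $s\le\frac p{p-1+a}$ such that
$$\max\Big\{1+p'\ell_0,\ p'\big(\tfrac1\gamma+\tfrac bp\big)\Big\}<s<\min\Big\{2-\tfrac1\gamma-2\ell_0,\ \tfrac{3-b}2\Big\}.$$

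We do not require $S(\rho,0)=0$, so a non-monotone part of the pressure can be placed in $S$. Let $H(\rho)=\rho\int_1^\rho P(z)z^{-2}dz$.

**Theorem 1.** *Assume (P), (S1), (S2), (E) and one of the following:*

*(i) $k>0$;*

*(ii) $k=0$ and $S(0,\cdot)$ is affine;*

*(iii) $k=a=0$, $s=p'$, and $S(0,\cdot)$ is strictly monotone.*

*Let $\rho_0\ge0$, $\int\rho_0>0$ and $W(\rho_0)+\rho_0|u_0|^2\in L^1$. Then (1.1) has a distributional solution on $[0,T)\times\mathbb T^d$ with data $(\rho_0,\rho_0u_0)$, such that*
$$W(\rho)+\rho|u|^2\in L^\infty L^1,\qquad W(\rho)^s+\Xi(\rho,Du)\in L^1(Q),\qquad u\in L^pW^{1,p/(1+b)}.$$
*With $e=\frac12\rho|u|^2+H(\rho)$ and $e_0$ its initial value, for a.e. $\tau$,*
$$\int e(\tau)+\int_0^\tau\!\!\int\big(S:Du+\nu|u|^2\big)\le\int e_0 .$$

**Corollary 2.** *Let $P=\rho^\gamma$. Weak solutions exist for all finite-energy data, vacuum included, in each of the following cases. The coefficients are assumed to lie in $C[0,\infty)\cap C^1(0,\infty)$.*

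*(a) $\gamma>\frac32$ if $d=2$, $\gamma>3$ if $d=3$, and $S=\mathbb A(\rho)Du$. Here $\mathbb A(\rho)$ is any symmetric operator on symmetric matrices with $c\le\mathbb A(\rho)\le C(1+\rho)^\alpha$, where $c>0$ and $0\le\alpha<\gamma/2$.*

*(b) $p>3$, $\gamma>\frac{p-1}{p-2}$, and $S=\mu(\rho)\langle Du\rangle^{p-2}Du$ with $0<c\le\mu\le C$.*

*Proof.* For (a), use case (ii) with $p=2$, $a=\alpha/\gamma$, and $s$ slightly larger than $4/3$. For (b), use case (iii). ∎

Part (a) covers unrelated viscosities $\mu(\rho),\lambda(\rho)$, as well as anisotropy of any size.

**Theorem 3.** *Let $d=2$ and $\Pi(h)=gh+c_1h^{-3}-c_2h^{-k-1}$, with $\mu_0,c_2>0$ and $g,c_1,\nu\ge0$. Assume either*

*(a) $\sigma>0$ and $k\ge3$, or*

*(b) $\sigma=0$, $g>0$ and $k>4$.*

*Suppose that $h_0\ge0$ and that $h^2+h^{-k}+h|u|^2+\sigma|\nabla h|^2$ is initially integrable. Then (1.2) has a distributional solution for which this quantity lies in $L^\infty L^1$, with $u\in L^2W^{1,3/2}$ and $\sqrt h\,Du\in L^2(Q)$. In case (a), also $h\in L^2W^{2,3/2}$.*

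Part (a) with $g=0$ and $k=3$ is the problem raised in [KLN], and $\nu=0$ gives their free-film model. It is proved in Section 6. Part (b) includes the Lennard-Jones law $k=8$.

*Proof of (b).* A primitive of $h\Pi'(h)$ has positive derivative outside a compact subset of $(0,\infty)$. So it equals $P-G$, where $P$ satisfies (P) with $\gamma=2$ and $G$ is smooth and bounded. Apply Theorem 1(i) to $S=2\mu_0h(\xi+\operatorname{tr}\xi\,I)+G(h)I$, with $p=2$, $a=\frac12$, $b=\frac1k$ and $s=\frac54$. ∎

Viscosities that vanish at $\rho=0$ are covered only together with a singular pressure. In particular, we do not settle the shallow-water system with no disjoining pressure.

### Method

Along trajectories of the coarse-grained velocity, we follow the energy contained in scales below $r$. The error terms in its balance are uniformly integrable on the set where this energy is at most $1$, and they converge pointwise as $r\to0$. A stopping-time argument then shows that almost no trajectory leaves this set.

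Several ingredients come from earlier work: coarse-grained energy balances [DR, DE], relative energy for measure-valued solutions [FGSW], the use of dissipation to control the pressure defect [BB], and Gronwall's lemma along trajectories for defect measures [LM].

## 2. Preliminaries

Write $\Sigma=S-PI$. The operator $\Delta^{-1}$ acts after subtracting the mean. We have
$$\rho H'-H=P,\qquad H''=P'/\rho>0,\qquad |P|+|H|\le CW,\qquad W\le C(H+C).$$

Fix $\ell>\ell_0$ so that (E) still holds with $\ell$ in place of $\ell_0$. Put $R=1/\ell$ and $p_0=p/(1+b)$. Then $W^{1,p_0}$ embeds compactly in $L^{R_1}$ for some $R_1>R$, and
$$\tfrac1\gamma+(2+p')\ell<1,\qquad\vartheta:=\ell s'\le\tfrac s{p'}\le1,\qquad p\gamma>d.\tag{2.1}$$
The last inequality needs checking only for $d=3>p$, where $\frac1\gamma<1-3\ell\le2-\frac3p\le\frac p3$. It follows that $R'\le s$ and
$$\|F\|_{R'}\le\|F\|_1^{1-\vartheta}\|F\|_s^\vartheta,\qquad L^\infty L^1\cap L^s(Q)\subset L^{p'}L^{R'}.\tag{2.2}$$
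If $\int\rho\ge c$ and $\|\rho\|_\gamma\le C$, the Korn and Poincaré inequalities give
$$\|w\|_{W^{1,m}}\le C\big(\|Dw\|_m+\|\sqrt\rho\,w\|_2\big),\qquad p_0\le m<\infty.\tag{2.3}$$

Write $F(\varrho|\rho)=F(\varrho)-F(\rho)-F'(\rho)(\varrho-\rho)$.

**Lemma 4.** *For $K>1$, $\rho\in[1/K,K]$, admissible $\varrho$ and symmetric $\xi,D$, we have $|P(\varrho|\rho)|\le C_KH(\varrho|\rho)$ and*
$$\big(S(\varrho,\xi)-S(\rho,D)\big):(\xi-D)\ge c_K\min(1,|\xi-D|^2)-C_K\langle D\rangle^pH(\varrho|\rho).$$

*Proof.* Suppose first that $\varrho\in[1/(2K),2K]$. Then $H(\varrho|\rho)\asymp|\varrho-\rho|^2$, which gives the first claim. By (S1), the left side of the second is at least
$$c\langle D\rangle^{p-2}|\xi-D|^2-C|\varrho-\rho|\langle D\rangle^{p-1}|\xi-D|,$$
and Young's inequality applies.

For other $\varrho$, strict convexity and growth give $H(\varrho|\rho)\ge cW(\varrho)$, and the first claim follows. By (S2), with $W,\Xi$ evaluated at $(\varrho,\xi)$, the left side of the second is at least
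$$\Xi-C_0W-CW^{a/p}\Xi^{1/p'}|D|-C\langle D\rangle^{p-1}\big(W^{b/p}\Xi^{1/p}+|D|\big)\ge-C\langle D\rangle^pW .$$
Since $W\ge1$, this suffices. ∎

## 3. The local energy inequality excludes oscillations

Extend all functions periodically to $\mathbb R^d$. Let $\eta(z)=c\,e^{-\langle z\rangle}$ have integral one, let $\eta_r=r^{-d}\eta(\cdot/r)$, and put
$$F_r(t,x)=\int\eta(z)F(t,x+rz)\,dz .$$
In integrals over $z$, fields are always evaluated at $(t,x+rz)$. Let $B_j=\{|z|<j\}$. We let $r\to0$ along a sequence in $(0,1)$.

For $0\le\rho\in C_w([0,T];L^\gamma)$ define the closed set
$$\mathcal A_{r,L}=\{(t,x):\rho_r\ge1/L,\ (\rho^\gamma)_r\le L\}.$$
By Hölder's inequality there are $j_0,c>0$, depending only on $L$, such that
$$|\{z\in B_{j_0}:\rho(t,x+rz)\ge c\}|\ge c\qquad\text{for }(t,x)\in\mathcal A_{r,L}.\tag{3.1}$$
Call a finite vector measure $Z$ on $[0,T]\times\mathbb T^d$ *negligible* if
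$$r^{-1}\int(1_{\mathcal A_{r,L}})_r\,d|Z|\to0\qquad\text{for every }L.$$
Such measures will account for oscillations of the velocity in the vacuum.

A *generalized solution* consists of a field $u\in L^pW^{1,p_0}$ and a Young measure on $Q$ in the variables $(\varrho,\xi)$. Averages with respect to the Young measure are denoted by bars. We require
$$\rho:=\bar\varrho\in C_w([0,T];L^\gamma),\quad\bar\xi=Du,\quad\bar W+\rho|u|^2\in L^\infty L^1,\quad\bar\Xi+\bar W^s\in L^1(Q).$$
With $e=\frac12\rho|u|^2+\bar H$ and some negligible $Z$, we also require
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u-\bar\Sigma)+\nu u=0,\tag{3.2}$$
$$\partial_te+\operatorname{div}(eu-\bar\Sigma u+Z)+\overline{S:\xi}+\nu|u|^2\le0.\tag{3.3}$$
These hold in distributions on $[0,T)\times\mathbb T^d$, with the initial values $\rho_0,\rho_0u_0,e_0$ of Theorem 1.

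**Theorem 5.** *Under (P), (S1), (S2) and (E), the Young measure of a generalized solution is concentrated on $\{\varrho=\rho\}$ a.e. in $Q$, and on $\{\xi=Du\}$ a.e. in $\{\rho>0\}$.*

*Proof.* Hölder's and Jensen's inequalities give
$$|Du|\le C\bar W^{b/p}\bar\Xi^{1/p},\qquad|\bar S|\le C\bar W^{a/p}\bar\Xi^{1/p'},\qquad\rho^\gamma+|\bar P|+|\bar H|\le C\bar W.\tag{3.4}$$
Since $p'(\frac1\gamma+\frac bp)<s$, it follows that $\rho\operatorname{div}u\in L^1(Q)$. Put
$$\mathcal E=\bar H-H(\rho)\ge0,\qquad\mathcal D=\overline{\min(1,|\xi-Du|^2)}.$$
Where $\rho=0$, the variable $\varrho$ vanishes almost surely. As $H$ is strictly convex, it suffices to prove $\rho(\mathcal E+\mathcal D)=0$.

**Step 1. The energy below scale $r$.** For a rigid motion $U(y)=U_0+\Omega y$, with $\Omega^T=-\Omega$, let $e_U=\frac12\rho|u-U|^2+\bar H$. Subtract from (3.3) the momentum equation multiplied by $U$, and add the continuity equation multiplied by $\frac12|U|^2$. Since $\bar\Sigma$ is symmetric,
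$$\partial_te_U+\operatorname{div}\big(e_Uu-\bar\Sigma(u-U)+Z\big)\le-\overline{S:\xi}-(\nu u+\rho\,\Omega U)\cdot(u-U).\tag{3.5}$$
Define
$$\mathcal E^r(t,x)=\min_U\Big\{(e_U)_r(t,x)+\tfrac12r^{8/3}|\Omega|^2\Big\}-H(\rho_r(t,x)).$$
For fixed $r$, conservation of mass bounds $\rho_r$ away from zero. So we are minimizing a strictly convex quadratic polynomial in $(U_0,\Omega)$. From now on, $U$ denotes the minimizer. By Jensen's inequality,
$$\mathcal E^r\ge\bar H_r-H(\rho_r)\ge0,\qquad\text{so}\qquad\liminf_{r\to0}\mathcal E^r\ge\mathcal E\quad\text{a.e.}\tag{3.6}$$
Let $\mathcal E^r_0$ be the same quantity formed from the initial data. Comparing with constant $U$ shows that $\mathcal E_0^r\to0$ a.e. on $\{\rho_0>0\}$.

Set
$$\tilde u=\frac{(\rho u)_r}{\rho_r},\qquad v(z)=\frac{(u-U)(x+rz)}r,\qquad z_*=\frac1{\rho_r}\int\eta\rho z\,dz .$$
Minimality in $U_0$ gives $\int\eta\rho v=0$, that is, $\tilde u=U(x+rz_*)$. Hence $(u-\tilde u)/r=v+\Omega z-\Omega z_*$. Also $\nabla\eta\cdot\Omega z=0$, because $\eta$ is radial.

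The field $\tilde u$ is continuous in $t$ and smooth in $x$, and $\partial_t\rho_r+\operatorname{div}(\rho_r\tilde u)=0$. Its flow $X$ therefore carries the measure $\mathbb P_r=(\rho_0)_r\,dx$ to $\rho_r(t)\,dx$. Along a trajectory,
$$\frac d{dt}\rho_r=\mathcal M^r:=\int\nabla\eta\cdot\rho\,(v-\Omega z_*)\,dz .$$

The nonconstant coefficients of the quadratic polynomial are moments of $\rho$ and $\rho u$, apart from the fixed penalty. By (3.2) they are absolutely continuous along $X$, and hence so is $U$. By minimality, we may differentiate $\mathcal E^r(t,X(t))$ with $U$ frozen. Testing (3.5) with $\eta_r(y-X(t))$ shows that $\mathcal E^r(t,X(t))$ has a right-continuous representative $\mathsf E(t)$ on $[0,T)$, with
$$\mathsf E(t)\le\mathcal E_0^r(X(0))+\int_0^t\mathcal R^r(t',X(t'))\,dt'+\mathcal Z(t).\tag{3.7}$$
Here
$$\mathcal Z(t)=\frac Cr\int_{[0,t]\times\mathbb R^d}\eta_r(y-X(t'))\,d|Z|(t',y),$$
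$$\mathcal R^r=\int\nabla\eta\cdot\big[e_U(v-\Omega z_*)-\bar\Sigma v\big]dz-\int\eta\big[\overline{S:\xi}+r\nu u\cdot v+r^2\rho\,\Omega^2z\cdot v\big]dz-H'(\rho_r)\mathcal M^r .$$
We used $\int\eta\rho v=0$ to remove the constant part of $\Omega U$.

**Step 2. The pointwise limit.** For a.e. $(t,x)$, the point $x$ is a Lebesgue point of $\rho$ in $L^\gamma$, of $\bar H$ and $\bar\Sigma$ in $L^{R'}$, and of $\overline{S:\xi}$ in $L^1$. By the a.e. $L^R$-differentiability of $W^{1,p_0}$ functions, we also have
$$\frac{u(x+rz)-u(x)}r\to\nabla u(x)z\quad\text{in }L^R_{\rm loc}.$$
At such a point the corresponding norms on $B_j$ grow at most polynomially in $j$, uniformly in $r$. So we may pass to the limit in integrals against $\eta$ and $\nabla\eta$.

Suppose $\rho(t,x)>0$. After subtracting $u(x)$ from $U$ and dividing by $r^2$, the minimization problem converges to that of minimizing $\rho(x)\int\eta|\nabla u(x)z-Y(z)|^2dz$ over rigid motions $Y$. Hence $\Omega$ tends to the skew part of $\nabla u(x)$, $v\to Du(x)z$, and $z_*\to0$.

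The kinetic part of $e_Uv$ is $\frac12r^2\rho|v|^2v$. It vanishes in the limit because $\frac1\gamma+3\ell<1$. Using $\int\nabla\eta\otimes z=-I$, we obtain $\mathcal M^r\to-\rho\operatorname{div}u$ and
$$\mathcal R^r\to\mathcal R=-\big(\bar H-H(\rho)+\bar P-P(\rho)\big)\operatorname{div}u-\overline{S:(\xi-Du)} .$$
Averaging Lemma 4 with $D=Du$ gives
$$\mathcal R\le C_K\langle Du\rangle^p\mathcal E-c_K\mathcal D\qquad\text{where }1/K\le\rho\le K.\tag{3.8}$$

**Step 3. Uniform integrability on the good set.** Fix $K>1$ and let
$$\mathcal G_r=\{1/K\le\rho_r\le K,\ \mathcal E^r\le1\}.$$
Constants may now depend on $K$. On $\mathcal G_r$ we have $\int\eta(\bar W+\rho|u-U|^2)\le C$, and
$$\int_{B_j}\big(\bar W+\rho|u-U|^2\big)dz\le Ce^j,\qquad|z_*|\le C,\qquad r^{4/3}|\Omega|\le C.\tag{3.9}$$
Let $\Omega_0$ be the skew part of the mean of $\nabla u$ over $B(x,r)$. With $f=\bar\Xi+\bar W^s+|u|^2\in L^1(Q)$ and a small $\varepsilon_0>0$, put
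$$N=1+r^{2/3}|\Omega_0|+\Big(\int e^{-\varepsilon_0|z|}f\,dz\Big)^{1/p}.$$
Young's convolution inequality gives $\|\Omega_0\|_{L^p(Q)}\le Cr^{-db/p}\le Cr^{-1/2}$. Thus $r^{2/3}\Omega_0\to0$ in $L^p(Q)$, and $N^p+|\Omega_0|$ converges in $L^1(Q)$ as $r\to0$. We claim that
$$|\mathcal R^r|+|\mathcal M^r|\le C\big(N^p+|\Omega_0|\big)\qquad\text{on }\mathcal G_r.\tag{3.10}$$

Write $\preceq$ for inequality up to a factor $Cj^Ce^{C\varepsilon_0j}$, where the constant in the exponential is absolute. On $B_j\setminus B_{j-1}$ we have $\eta+|\nabla\eta|\le Ce^{-j}$. Therefore, if $\beta<1$ and $\varepsilon_0$ is small,
$$\int_{B_j}|F|\preceq e^{\beta j}A\ \text{ for all }j\quad\Longrightarrow\quad\int\langle z\rangle(\eta+|\nabla\eta|)|F|\le CA.\tag{3.11}$$

Let $v_0$ be $u(x+rz)/r$ minus the rigid motion that makes the means of $v_0$ and of the skew part of $\nabla v_0$ vanish on $B_1$. That rigid motion has gradient $\Omega_0$. By scaling, the Korn–Sobolev inequality on $B_j$ holds for such functions with constant $Cj^C$. With (3.4) and (3.9), this gives
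$$\|v_0\|_{L^R(B_j)}\preceq\|Du\|_{L^{p_0}(B_j)}\preceq e^{jb/p}N,\qquad\|\rho\|_{L^{R'}(B_j)}\preceq e^{j/\gamma}.$$
Since $b/p<\ell$, (2.1) and (3.11) yield $\int\eta\langle z\rangle\rho|v_0|\le CN$.

Write $v=v_0-Y$, where $Y$ is rigid and $\nabla Y=\Omega-\Omega_0$. The Euler–Lagrange equation for $U$, tested with $Y$, reads
$$\int\eta\rho|Y|^2+r^{2/3}|\nabla Y|^2=\int\eta\rho\,v_0\cdot Y-r^{2/3}\Omega_0:\nabla Y.$$
Put $\|Y\|=|Y(0)|+|\nabla Y|$. By (3.1) the left side is at least $c\|Y\|^2$, and the right side is at most $CN\|Y\|$. Hence
$$\|v\|_{L^R(B_j)}\preceq e^{jb/p}N,\qquad\int\eta\langle z\rangle\rho|v|\le CN,\qquad|\Omega|\le|\Omega_0|+CN.\tag{3.12}$$
This bounds $\mathcal M^r$ and the term containing $e_U\Omega z_*$. We treat the remaining terms of $\mathcal R^r$ in turn.

* *Dissipation.* We have $\int\eta|\overline{S:\xi}|\le C\int\eta\bar\Xi\le CN^p$.

* *Centrifugal term.* By (3.9) and (3.12), $r^2|\Omega|^2\le Cr^{2/3}|\Omega|\le CN$. So this term is at most $CN^2$.

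* *Stress, internal energy and friction.* By (2.2), (3.4), (3.9) and $\vartheta/s\le1/p'$,
$$\|\bar S\|_{L^{R'}(B_j)}\preceq e^{ja/p}N^{p-1},\quad\|\bar W\|_{L^{R'}(B_j)}\preceq e^{j(1-\vartheta)}N^{p-1},\quad\|u\|_{L^{R'}(B_j)}\preceq N^{p-1}.$$
Multiply by the bound for $v$. Then (3.11) applies, because $a+b<p$ and $\vartheta>\ell>b/p$.

* *Kinetic flux.* Since $r\le1$,
$$\rho|u-U|^2|v|\le(\rho|u-U|^2)^{1/p}\rho^{1/p'}|v|^{1+2/p'}.$$
By (2.1), $\frac1p+\frac1{p'}\big(\frac1\gamma+(2+p')\ell\big)<1$, so Hölder's inequality applies. The integral over $B_j$ is $\preceq e^{\beta j}N^{1+2/p'}$, with
$$\beta=\tfrac1p+\tfrac1{p'}\big(\tfrac1\gamma+(2+p')\tfrac bp\big)<1.$$
Finally, $1+2/p'\le p$ because $p\ge2$.

This proves (3.10).

**Step 4. Gronwall's lemma up to a stopping time.** Let
$$\mathcal G=\{1/K\le\rho\le K,\ \mathcal E\le1\},\qquad\Lambda=C_K\langle Du\rangle^p1_{\mathcal G}.$$
Since $\bar W$ is bounded on $\mathcal G$, (3.4) gives $\Lambda\in L^1(Q)$. By (3.6), almost every point that lies in infinitely many $\mathcal G_r$ lies in $\mathcal G$. Hence (3.6), (3.8), (3.10) and Vitali's theorem give
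$$\omega^r:=1_{\mathcal G_r}\big(\mathcal R^r-\Lambda\mathcal E^r+c_K\mathcal D\big)_+\to0\ \text{ in }L^1(Q),\qquad\limsup_{r\to0}\iint_{\mathcal G_r}|\mathcal M^r|\le\|\rho\operatorname{div}u\|_1.\tag{3.13}$$

Call a trajectory *retained* if $|\log(\rho_0)_r|\le\frac12\log K$ and $\mathcal E^r_0\le1$ at its starting point. For such a trajectory, let $\tau$ be the infimum of the times at which $\mathsf E>1$ or $\rho_r\notin[1/K,K]$. Put $\tau=T$ if there are no such times.

The trajectory lies in $\mathcal G_r$ for a.e. $t<\tau$. For some $L=L(K)$, it therefore lies in the closed set $\mathcal A_{r,L}$ for every $t\in[0,\tau]$. Integrating over retained trajectories and changing variables by the flow, we find
$$\int\!\!\int_0^\tau\Lambda\,dt\,d\mathbb P_r\le K\|\Lambda\|_1,$$
$$\int\Big(\int_0^\tau\omega^rdt+\mathcal Z(\tau)\Big)d\mathbb P_r\le K\|\omega^r\|_1+\frac{CK}r\int(1_{\mathcal A_{r,L}})_r\,d|Z|\to0 .$$
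By (3.7) and Gronwall's lemma, for $t\le\tau$ with $t<T$,
$$\mathsf E(t)+c_K\int_0^t\mathcal D\le\Big(\mathcal E_0^r+\int_0^\tau\omega^r+\mathcal Z(\tau)\Big)\exp\int_0^\tau\Lambda .\tag{3.14}$$
The right side tends to zero in $\mathbb P_r$-measure.

If $\tau<T$, then either $\mathsf E(\tau)\ge1$ or $\int_0^\tau|\mathcal M^r|/\rho_r\,dt\ge\frac12\log K$. By (3.13) and (3.14), the trajectories that are not retained or have $\tau<T$ have, in the limit $r\to0$, measure at most
$$\epsilon(K)=\int_{\{|\log\rho_0|\ge\frac12\log K\}}\rho_0+\frac{2\|\rho\operatorname{div}u\|_1}{\log K}.$$
On all other trajectories (3.14) holds up to time $T$. By Fatou's lemma,
$$\iint\rho\big(\min(1,\mathcal E)+\mathcal D\big)\le\liminf_{r\to0}\iint\rho_r\big(\min(1,\mathcal E^r)+\mathcal D\big)\le2T\epsilon(K).$$
Since $\epsilon(K)\to0$ as $K\to\infty$, the theorem follows. ∎

## 4. Compactness

We pass to subsequences without comment.

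**Lemma 6.** *Let $m\ge2$ and $m\gamma>d$. Suppose that $\rho_n\to\rho$ in $C_w([0,T];L^\gamma)$, that $A_n$ is bounded in $L^{m'}(Q)$, that $w_n$ is bounded in $L^mW^{1,m}$, and that $\sqrt{\rho_n}\,w_n\to0$ in $L^mL^2$. Then every weak-star limit $Z$ of $A_nw_n$ is negligible.*

*Proof.* Let $|w_n|^m\rightharpoonup\mathfrak w$ and $|\nabla w_n|^m\rightharpoonup\mathfrak g$ as measures. Disintegrate both with respect to the time marginal $\mathfrak m$ of $\mathfrak w+\mathfrak g$, with fibres $\mathfrak w_t$ and $\mathfrak g_t$. For every $\lambda>0$,
$$|\nabla|w_n|^m|\le(m-1)\lambda^{m'}|w_n|^m+\lambda^{-m}|\nabla w_n|^m .$$
Pass to the limit, convolve, and optimize in $\lambda$. For $\mathfrak m$-a.e. $t$ this gives $|\nabla(\mathfrak w_t)_r^{1/m}|^m\le(\mathfrak g_t)_r$. Hence $\mathfrak w_t=\zeta_t^m\,dx$ with $\|\zeta_t\|_{W^{1,m}}\le C$.

Since $m\gamma>d$, the space $W^{1,m}$ embeds compactly in $L^{m_1\gamma'}$ for some $m_1>m$. Interpolating between $L^2(\rho_ndx)$ and $L^{m_1}(\rho_ndx)$ gives $\iint\rho_n|w_n|^m\to0$. Compactness also gives
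$$\|(|w|^m)_r-|w|^m\|_{\gamma'}\le o(1)\|w\|_{W^{1,m}}^m\qquad(r\to0).$$
Therefore $\int\rho_r\,d\mathfrak w\to0$. By Fatou's lemma, $\rho(t)\zeta_t=0$ for $\mathfrak m$-a.e. $t$.

By (3.1) and Poincaré's inequality on the balls $B_j$, at points of $\mathcal A_{r,L}$ we have $(\zeta_t^m)_r\le Cr^m\int e^{-|z|/2}|\nabla\zeta_t|^mdz$. Thus
$$r^{-m}\int(1_{\mathcal A_{r,L}})_r\,d\mathfrak w\le C\iint|\nabla\zeta_t|^m\beta_r\,dx\,d\mathfrak m,\qquad\beta_r=\int e^{-|z|/2}1_{\mathcal A_{r,L}}\,dz .$$
The functions $\beta_r$ are bounded. They tend to zero in measure on $\{\rho(t)=0\}$, because $1_{\mathcal A_{r,L}}\le L\rho_r$. On $\{\rho(t)>0\}$ we have $\nabla\zeta_t=0$ a.e. So the right side tends to zero. By Hölder's inequality,
$$r^{-1}\int(1_{\mathcal A_{r,L}})_r\,d|Z|\le C\Big(r^{-m}\int(1_{\mathcal A_{r,L}})_r\,d\mathfrak w\Big)^{1/m}\to0.\qquad∎$$

Fix $q\ge\max(p,\gamma+1,s',8)$. For small $\delta\ge0$ define
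$$\begin{gathered}P_\delta=P(\rho+\delta)+\delta\rho^{q-1},\qquad W_\delta=W(\rho+\delta)+\delta\rho^{q-1},\\ S_\delta=S(\rho+\delta,\xi)+\delta\langle\xi\rangle^{q-2}\xi .\end{gathered}\tag{4.1}$$
Define $H_\delta,\Xi_\delta,\Sigma_\delta$ from these as before. Uniformly in $\delta$, we have $|P_\delta|+|H_\delta|\le CW_\delta$ and $W_\delta\le C(H_\delta+C)$.

**Proposition 7.** *Assume the hypotheses of Theorem 1. Let $\delta_n\ge0$ tend to zero, and let a subscript $n$ denote the laws (4.1) with $\delta=\delta_n$, evaluated at $(\rho_n,Du_n)$. Suppose that:*

*(a) $\sup_t\int(\rho_n|u_n|^2+W_n)+\iint\Xi_n\le C$.*

*(b) $W_n=W_n'+\delta_n^{1/q}W_n''$, where $W_n',W_n''\ge0$ are bounded in $L^s(Q)$ and $L^{q'}(Q)$ respectively.*

*(c) The equations (1.1) hold for these laws, up to errors tending to zero in some space $L^2H^{-M}$. The inequality*
$$\partial_te_n+\operatorname{div}(e_nu_n-\Sigma_nu_n)+S_n:Du_n+\nu|u_n|^2\le0\tag{4.2}$$
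*holds up to errors tending to zero in distributions on $[0,T)\times\mathbb T^d$. The initial values converge in $L^1$ to $\rho_0,\rho_0u_0,e_0$.*

*Then a subsequence converges to a solution as in Theorem 1, and $\rho_n\to\rho$ in $L^1(Q)$. In case (iii) with $\delta_n\equiv0$, the limit also satisfies (4.2).*

*Proof.* **Velocity.** By (S2) and (2.3), $u_n$ is bounded in $L^pW^{1,p_0}$ and $\delta_n^{1/q}u_n$ is bounded in $L^qW^{1,q}$. Let $u_n\rightharpoonup u$ and $w_n=u_n-u$.

By the equations, $\rho_n$ converges in $C_w([0,T];L^\gamma)$ and $\rho_nu_n$ converges in $C_w([0,T];L^{2\gamma/(\gamma+1)})$. By (2.1), both Lebesgue spaces embed compactly in $(W^{1,p_0})^*$. So $\rho_nu_n\rightharpoonup\rho u$ and $\iint\rho_n|u_n|^2\to\iint\rho|u|^2$, whence $\iint\rho_n|w_n|^2\to0$. Since $\|\sqrt{\rho_n}w_n(t)\|_2\le C(1+\|u(t)\|_R)$, dominated convergence gives
$$\sqrt{\rho_n}\,w_n\to0\quad\text{in }L^pL^2.\tag{4.3}$$
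Interpolating with $L^pL^{R_1}$, we get $w_n1_{\{\rho_n\ge\epsilon\}}\to0$ in $L^pL^R$ for each $\epsilon>0$. If $k>0$, then $|\{\rho_n(t)<\epsilon\}|\le C(\epsilon+\delta_n)^k$, and so $w_n\to0$ in $L^pL^R$.

Write $\rho_n|u_n|^3=(\rho_n|u_n|^2)^{1-\theta}\rho_n^\theta|u_n|^{1+2\theta}$, with $\theta$ slightly less than $1/p'$. By (2.1), this is bounded in $L^m(Q)$ for some $m>1$. Together with (4.3), this identifies the weak limits of $\rho_nu_n\otimes u_n$ and $\rho_n|u_n|^2u_n$ as $\rho u\otimes u$ and $\rho|u|^2u$.

**The limit is a generalized solution.** Take the Young measure generated by $(\rho_n,Du_n)$. By (a), it is carried by admissible densities. By (S2), $S(\rho_n+\delta_n,Du_n)$ is bounded in $L^{p'}L^s$. So $W_n,P_n,H_n,S_n$ are uniformly integrable, and they converge weakly to $\bar W,\bar P,\bar H,\bar S$. This gives (3.2). Fatou's lemma for Young measures gives the required integrability. Since $\Xi_n\ge0$, it also bounds the limit of $S_n:Du_n$ from below by $\overline{S:\xi}$.

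It remains to treat the flux $\Gamma_nu_n$, where $\Gamma_n=H_nI-\Sigma_n$. By (a), (b) and (2.2), we can write $\Gamma_n=\Gamma_n'+\delta_n^{1/q}\Gamma_n''$, with $\Gamma_n'$ bounded in $L^{p'}L^{R'}$ and $\Gamma_n''$ bounded in $L^{q'}(Q)$. If $k=0$, then $\Gamma_n'1_{\{\rho_n<1\}}$ is also bounded in $L^{p'}(Q)$. Now
$$\Gamma_nu_n=\Gamma_n'u+\Gamma_n'w_n+\Gamma_n''\,\delta_n^{1/q}u_n .$$

* The first term converges weakly to $(\bar HI-\bar\Sigma)u$.
* The second tends to zero in $L^1$ if $k>0$. If $k=0$, its part on $\{\rho_n\ge1\}$ tends to zero, and the rest has a negligible limit by Lemma 6 with $m=p$.
* The third has a negligible limit by Lemma 6 with $m=q$.

This proves (3.3).

**Identification of the stress.** By Theorem 5, $\rho_n\to\rho$ in $L^1(Q)$, and $\bar S=S(\rho,Du)$ on $\{\rho>0\}$. In case (i), $\rho>0$ a.e. In case (ii), $S(0,\cdot)$ is affine and monotone, so on $\{\rho=0\}$ we have $\bar S=S(0,Du)$ and $\overline{S:\xi}\ge\bar S:Du$. Integrating (3.3) in space finishes both cases.

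In case (iii), (E) implies $p>3$ and $\gamma>p'$. So $u\in L^pL^\infty$, and $\rho u\otimes u$, $P(\rho)$, $\bar S$ all lie in $L^{p'}(Q)$. By convexity, $\mathcal K=\frac12\int\rho|u|^2$ satisfies
$$\mathcal K(t+\theta)-\mathcal K(t)\ge\int[\rho u]_t^{t+\theta}\cdot u(t)-\frac12\int[\rho]_t^{t+\theta}|u(t)|^2 .$$
Insert (3.2), divide by $\theta$, integrate over $(0,\tau)$, and let $\theta\downarrow0$. The convective terms cancel in the limit, and $\mathcal K$ is lower semicontinuous at $t=0$. Thus for a.e. $\tau$,
$$\mathcal K(\tau)+\int_0^\tau\!\!\int\big(\bar\Sigma:Du+\nu|u|^2\big)\ge\mathcal K(0).$$
Since $\rho\in L^\infty L^{p'}$ and $u\in L^pW^{1,p}$, the continuity equation can be renormalized [DL]. Truncating $P$ and passing to the limit gives $\big[\int H(\rho)\big]_0^\tau=-\int_0^\tau\!\int P\operatorname{div}u$. Hence
$$\int e(\tau)+\int_0^\tau\!\!\int\big(\bar S:Du+\nu|u|^2\big)\ge\int e_0.\tag{4.4}$$
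Comparison with (3.3) gives
$$\iint\overline{(S(\rho,\xi)-S(\rho,Du)):(\xi-Du)}\le0.$$
By strict monotonicity, the Young measure is concentrated on $\xi=Du$ a.e. in $Q$.

Finally let $\delta_n\equiv0$, and let $\chi\in C_c^\infty[0,T)$ be nonincreasing. Comparing (4.4) with (4.2) gives $\limsup\iint\chi\Xi_n\le\iint\chi\,\Xi(\rho,Du)$. Since $\Xi_n\ge0$ converges in measure, $\chi\Xi_n$ converges in $L^1$. By (S2), (2.3) and (4.3), $u_n\to u$ in $L^p(0,\tau;W^{1,p})$ for every $\tau<T$. So $Z=0$ on $[0,T)\times\mathbb T^d$. ∎

## 5. Proof of Theorem 1

**Step A. The regularized laws.** Fix $\delta>0$ and smooth data with positive density. The laws (4.1) satisfy case (iii) of Theorem 1, with $(\gamma,k,p,a,b,s)$ replaced by $(q-1,0,q,0,0,q')$. Indeed,
$$|S|\le C\,\Xi^{(p-1+a)/p}\le C\,\Xi^{1/q'}$$
because $q'\le s$, and the other conditions are immediate. We show that these laws admit a weak solution satisfying (4.2). In this step we omit the subscript $\delta$.

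Fix an integer $M\ge2q$. For $\varepsilon,\kappa>0$, put $j=\rho u-\varepsilon\nabla\rho$ and consider
$$\partial_t\rho+\operatorname{div}j=0,\qquad\partial_t(\rho u)+\operatorname{div}(u\otimes j)+\kappa\Delta^{2M}u+\nu u=\operatorname{div}\Sigma,\tag{5.1}$$
where $\operatorname{div}(u\otimes j)=\partial_l(j_lu)$. Strong solutions satisfy
$$\begin{aligned}\partial_te+\operatorname{div}(eu-\Sigma u)+S:Du+\nu|u|^2&+\varepsilon H''|\nabla\rho|^2\\&=\varepsilon\operatorname{div}\big(\tfrac12|u|^2\nabla\rho+\nabla H\big)-\kappa u\cdot\Delta^{2M}u.\end{aligned}\tag{5.2}$$

We use the Galerkin scheme of [FNP]: take $u$ to be a trigonometric polynomial, solve the parabolic equation for $\rho$, and solve the projected momentum equation locally in time by contraction. The spatial integral of (5.2) holds for this scheme. With (S2) and Gronwall's lemma, it bounds the energy and bounds $u$ in $L^2H^{2M}$.

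The maximum principle then bounds $\rho$, $1/\rho$ and $\nabla\rho$. So the Galerkin solutions exist on $[0,T]$, and $u$ is bounded in $L^\infty L^2$ and, by interpolation, in $L^{2q}W^{2,\infty}$. By (S1), all terms of the momentum equation other than $\rho\partial_tu+\kappa\Delta^{2M}u$ are bounded in $L^2(Q)$. Testing with $\partial_tu$ bounds $u$ in $H^1L^2\cap L^\infty H^{2M}$. By compactness, the Galerkin solutions converge to a strong solution of (5.1).

From (5.2) and $H''\ge c(1+\rho^{q-3})$ we obtain, uniformly in $\varepsilon$ and $\kappa$, the bound (a) of Proposition 7 and
$$\|u\|_{L^qW^{1,q}}+\sqrt\kappa\,\|u\|_{L^2H^{2M}}+\sqrt\varepsilon\,\|\nabla\rho\|_{L^2(Q)}+\sqrt\varepsilon\,\|\nabla\rho^{(q-1)/2}\|_{L^2(Q)}\le C.$$
For fixed $\varepsilon$, the pressure is therefore bounded in $L^{5/3}(Q)$, and $\rho$ is bounded in $L^2H^1\cap L^\infty L^{q-1}$. So there is a spatial mollifier $J=J_\varepsilon$ with $\iint|P||\rho-J\rho|\le1$ for all $\kappa$.

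Test the momentum equation with $\varphi=\nabla\Delta^{-1}J\rho$. The $\kappa$-term is at most $C_\varepsilon\sqrt\kappa$, and we choose $\kappa=\kappa(\varepsilon)\le\varepsilon$ to make it at most $1$. The fields $j$ and $\partial_t\varphi=-\nabla\Delta^{-1}\operatorname{div}Jj$ are bounded in $L^2(Q)$. Also $u$ is bounded in $L^qL^\infty$, and $\varphi$ is bounded in $L^\infty W^{1,q-1}$. So the inertial and friction terms are bounded. The stress term is at most $C\|\rho\|_{L^q(Q)}$. Therefore
$$\iint\rho^q\le C+C\|\rho\|_{L^q(Q)},$$
which gives hypothesis (b).

As $\varepsilon\to0$, the extra terms in (5.1) tend to zero in $L^2H^{-2M}$. The $\varepsilon$-divergence in (5.2) tends to zero in distributions. For a test function $\phi\ge0$, interpolation gives
$$\kappa\iint\phi\,u\cdot\Delta^{2M}u\ge-C_\phi\,\kappa\|u\|_{L^2H^{2M}}\|u\|_{L^2H^{2M-1}}\to0 .$$
So hypothesis (c) holds. Proposition 7, applied to the laws $P_\delta,S_\delta$ with $\delta_n\equiv0$, gives a weak solution satisfying (4.2). By [DL], its continuity equation is renormalized.

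**Step B. The limit $\delta\to0$.** Truncate and mollify the data, slowly as $\delta\to0$, so that the initial density, momentum and energy density converge in $L^1$. The solutions from Step A satisfy (c) exactly, and (a) by the energy inequality. It remains to prove (b).

Set
$$\Psi(w)=\big(w^{1-s}+(w/\delta)^{-1/(q-1)}\big)^{-1},\qquad F(\rho)=\frac{\rho-1}{\rho+1}\Psi(W_\delta(\rho)),\qquad\mathcal I=\iint W_\delta\Psi(W_\delta).$$
We have $\mathcal I<\infty$ because $\rho\in L^q(Q)$. Uniformly in $\delta$,
$$|F|+|\rho F'|\le C\Psi(W_\delta)\le CW_\delta^{s-1},\qquad P_\delta F\ge cW_\delta\Psi(W_\delta)-C,$$
$$\iint\big(|F|^{s'}+\delta|F|^q\big)\le2\mathcal I.$$
For the lower bound on $P_\delta F$, note that where $W_\delta$ is large, $\rho$ is far from $1$, $|P_\delta|\asymp W_\delta$, and $P_\delta$ has the sign of $\rho-1$.

Test the momentum equation with $\varphi=\nabla\Delta^{-1}F(\rho)$. This is admissible, since for fixed $\delta$ we have $\nabla\varphi\in L^q(Q)$ and
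$$\partial_t\varphi=-\nabla\Delta^{-1}\big[\operatorname{div}(Fu)+(\rho F'-F)\operatorname{div}u\big]\in L^2(Q).$$
The pressure term is at least $c\mathcal I-C$. The two parts of $S_\delta$ contribute at most $C\mathcal I^{1/s'}+C\mathcal I^{1/q}$.

To bound the other terms, put $m=1/(s-1)>2$. Then $\varphi$ is bounded in $L^\infty W^{1,m}\subset L^\infty L^{2m}$. By (E),
$$\tfrac1m+\tfrac1{p_0}<1,\qquad\tfrac1\gamma+2\ell+\tfrac1m<1 .$$
The first inequality and Sobolev's embedding bound $\partial_t\varphi$ in $L^2L^{m_1}$, where $\frac1{m_1}=\frac1m+\ell$. The second inequality then bounds
$$\iint\rho|u||\partial_t\varphi|,\qquad\iint\rho|u|^2|\nabla\varphi|,\qquad\sup_t\int\rho|u||\varphi|.$$
The friction term is also bounded. Hence $\mathcal I\le C$.

Since $w\Psi(w)\asymp\min\{w^s,(\delta^{-1/q}w)^{q'}\}$, splitting $Q$ according to which term is smaller gives (b). Proposition 7 now completes the proof of Theorem 1. ∎

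## 6. Proof of Theorem 3(a)

With surface tension, we obtain second derivatives of $h$ by testing with $\nabla\log(1+h)$, in place of the BD multiplier $\nabla\log h$. The viscous term can then be absorbed without any cancellation.

Write $S=2\mu_0h(Du+\operatorname{div}u\,I)$, and take $V$ and $P$ with $V'=\Pi$ and $P'=h\Pi'$. The capillary force is understood as $h\nabla\Delta h=\operatorname{div}\mathbb K$, where
$$\mathbb K=\big(h\Delta h+\tfrac12|\nabla h|^2\big)I-\nabla h\otimes\nabla h .$$

**Approximation.** Take smooth data, with positive height, converging in the energy space slowly enough that $\varepsilon\int|u_{0,\varepsilon}|^2\to0$. Consider
$$\partial_th+\operatorname{div}(hu)=\varepsilon\Delta h,\qquad\partial_t\big((h+\varepsilon)u\big)+\operatorname{div}\mathbb F+\nu u=0,$$
$$\mathbb F=u\otimes(hu-\varepsilon\nabla h)-S-\varepsilon\nabla u+PI-\sigma\mathbb K .$$
The Galerkin solutions satisfy
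$$\frac d{dt}\int\Big(\tfrac{h+\varepsilon}2|u|^2+V+\tfrac\sigma2|\nabla h|^2\Big)+\int\big(S:Du+\nu|u|^2\big)+\varepsilon\int\big(|\nabla u|^2+\sigma|\Delta h|^2+\Pi'|\nabla h|^2\big)=0.$$
Since $\Pi'\ge ch^{-k-2}-C$, the Gronwall, Korn and Ladyzhenskaya inequalities give the uniform bounds
$$\begin{gathered}h\in L^\infty H^1,\quad h^{-k}\in L^\infty L^1,\quad\sqrt{h+\varepsilon}\,u\in L^\infty L^2,\quad\sqrt h\,Du\in L^2(Q),\\ u\in L^2W^{1,3/2}\subset L^2L^6,\quad\sqrt\varepsilon\,u\in L^4(Q),\quad\sqrt\varepsilon\,G,\ \sqrt\varepsilon\,\nabla h^{-k/2}\in L^2(Q),\end{gathered}\tag{6.1}$$
where $G=|\nabla u|+|\nabla^2h|+|\nabla h|^2$.

For fixed $\varepsilon$, the pressure is bounded in $L^2(Q)$, and $h$ is compact in $L^2H^1$ by the Aubin–Lions lemma. The Galerkin projection of $(h+\varepsilon)u$ is compact in $L^2H^{-1}$. Pairing it with $u$ gives strong convergence of $u$ in $L^2(Q)$. We obtain a weak solution of the $\varepsilon$-system satisfying (6.1).

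**Second derivatives of $h$.** Let $w=1+h$, $\phi=\log w$ and $\psi=h-\log w$, so that $\psi'=h/w$. Then
$$\frac d{dt}\int(h+\varepsilon)u\cdot\nabla\phi=\int\mathbb F:\nabla^2\phi-\int\operatorname{div}\big((h+\varepsilon)u\big)\partial_t\phi-\nu\int u\cdot\nabla\phi.\tag{6.2}$$

To justify (6.2), mollify $\phi$ in space. For fixed $\varepsilon$, the functions
$$\mathbb F/w,\qquad w\nabla^2\phi,\qquad w^{-1/2}\operatorname{div}((h+\varepsilon)u),\qquad w^{1/2}\partial_t\phi$$
lie in $L^2(Q)$. If $w_B$ is the mean of $w$ on a ball, then both $w/w_B$ and $w_B/w$ are at most $1+|w-w_B|$. By the two-dimensional Poincaré inequality, $w$ and $w^2$ are therefore $A_2$ weights, uniformly in time. The maximal operator is bounded on $L^2$ with such a weight [Mu]. So the mollifications converge in the weighted spaces, and (6.2) follows.

We estimate the terms of (6.2). Integration by parts, valid for $h\in H^2$ and $u\in H^1$, gives
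$$\int hu\otimes u:\nabla^2\phi+\int\frac{(\operatorname{div}(hu))^2}w=\int\Big(\frac{h^2}w-\psi\Big)(\operatorname{div}u)^2+\int\psi\,\partial_iu_l\,\partial_lu_i\le C\int h|Du|^2 .$$
Here we used $0\le\psi\le h$ and $\partial_iu_l\,\partial_lu_i\le|Du|^2$. Next,
$$\int\mathbb K:\nabla^2\phi=\int\Delta h\,\Delta\psi=\frac13\int\psi'|\Delta h|^2+\frac23\int\psi'|\nabla^2h|^2-\frac13\int\psi'''|\nabla h|^4 .$$
The last identity is from [DGG]. It follows by integrating the divergences of $\psi''|\nabla h|^2\nabla h$ and $\psi'(\nabla^2h-\Delta h\,I)\nabla h$. Since $\psi'''=-2w^{-3}$, its time integral controls
$$\mathcal J=\iint\Big(\frac hw|\nabla^2h|^2+\frac{|\nabla h|^4}{w^3}\Big).$$

The viscous term is at most $C\|\sqrt h\,Du\|_2\|\sqrt h\,\nabla^2\phi\|_2\le C\mathcal J^{1/2}$. The pressure term is $-\iint\psi'\Pi'|\nabla h|^2\le C$. The terms carrying a factor $\varepsilon$ are at most
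$$C\varepsilon\iint G\big(G+|u||\nabla\phi|\big)\le C+C\mathcal J^{1/4}.$$
The friction term and the boundary terms in time are bounded by (6.1). Hence $\mathcal J\le C$, uniformly in $\varepsilon$. Since $(w/h)^{1/2}$ and all positive powers of $w$ are bounded in $L^\infty L^6$,
$$\nabla^2h,\quad|\nabla h|^2,\quad\mathbb K\qquad\text{are bounded in }L^2L^{3/2}.\tag{6.3}$$

**The singular pressure.** Test with $\varphi=\nabla\Delta^{-1}F$, where $F=h^{-1/2}$. This is justified by using $(h+\theta)^{-1/2}$ and letting $\theta\to0$. The field $\varphi$ is bounded in $L^\infty W^{1,6}$, and $\mathbb F-PI$ is bounded in $L^1L^{6/5}$. Moreover,
$$\partial_tF=\operatorname{div}(\varepsilon\nabla F-Fu)+\Big(\tfrac32F\operatorname{div}u-\tfrac34\varepsilon h^{-5/2}|\nabla h|^2\Big).$$
By (6.1) and (6.3), the field under the divergence is bounded in $L^2(Q)$, and the last bracket is bounded in $L^1L^{6/5}$. So $\partial_t\varphi$ is bounded in $L^2(Q)+L^1L^3$, while $(h+\varepsilon)u$ is bounded in $L^2(Q)\cap L^\infty L^{3/2}$. It follows that $\iint h^{-k-1/2}\le C$. In particular, $P(h)$ is uniformly integrable.

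**The limit $\varepsilon\to0$.** By (6.1), (6.3) and the Aubin–Lions lemma, $h_\varepsilon\to h$ in $L^2H^1$ and in $C([0,T];L^m)$ for every finite $m$. The momentum converges to $hu$ in $C_w([0,T];L^{3/2})$, hence strongly in $C([0,T];(W^{1,3/2})^*)$. Also $u_\varepsilon\rightharpoonup u$ in $L^2W^{1,3/2}$. These convergences identify the limits of $hu\otimes u$, $S$, $\mathbb K$ and $P$. The $\varepsilon$-terms vanish by (6.1). The limit solves (1.2) and has the stated bounds. ∎
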